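# The Kalai–Sarkaria and Charney–Davis conjectures

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Kalai–Sarkaria conjecture: the algebraic shifting of a complex that embeds topologically in $S^{d-1}$ lies in the shifting of the boundary of a cyclic $d$-polytope. This holds for symmetric and exterior shifting in characteristic $0$, and for exterior shifting in characteristic $2$. It fails in every odd characteristic. A noncommutative version of the method proves the Singer conjecture for closed aspherical manifolds with virtually special fundamental group. The Charney–Davis conjecture follows in all dimensions.

## 1. Introduction

### Algebraic shifting

Guterman and Nevo [GN] study the matroids $M(H)$ whose bases are the uniform hypergraphs with exterior shifting equal to an initial lex-segment $H$. They ask for a description of these matroids. The central conjecture about them says that embeddability forces independence.

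We use the conventions of [GN] for exterior and symmetric shifting, $\Delta^e$ and $\Delta^s$. For $n>d\ge1$, let $\Delta(d,n)$ be the complex whose facets are the $d$-sets $S\subseteq[n]$ such that
$$j\notin S\ \Longrightarrow\ [j+1,\,d-j+2]\subseteq S .$$
This is the shifting of the boundary of the cyclic $d$-polytope. Kalai and Sarkaria conjectured that $\Delta(K)\subseteq\Delta(d,n)$ whenever $K$ has $n$ vertices and embeds in $S^{d-1}$ [Kal, Conjecture 27].

For $1\le s\le r$, put
$$T(r,s)=[s+1,\,r+s+1]\setminus\{r+1\}.$$
The exterior conjecture says that, whenever $r+s=d+1$, the $r$-element faces of $K$ are independent in $M(H)$ for $H=\{S:S<_{\rm lex}T(r,s)\}$.

For triangulated spheres, the symmetric conjecture is the hard Lefschetz theorem behind the $g$-theorem [Adi, PP, APP, KX]. It extends to PL embedded complexes by [AP]. The exterior conjecture was known in special cases, including planar graphs (see [Nev]) and strongly edge decomposable spheres [Mur]. To our knowledge it was open even for simplicial polytopes.

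An *almost embedding* of $K$ is a continuous map under which disjoint faces have disjoint images.

**Theorem A.** *Let $K$ be a simplicial complex on $[n]$ that almost embeds in $S^{d-1}$, where $n>d$. Then $\Delta^e(K)\subseteq\Delta(d,n)$ in characteristics $0$ and $2$, and $\Delta^s(K)\subseteq\Delta(d,n)$ in characteristic $0$.*

The proof uses no earlier Lefschetz theorem. It also gives the Grünbaum–Kalai–Sarkaria inequality $f_k\le(k+2)f_{k-1}$ for all topological embeddings in $S^{2k}$. The PL case is due to Adiprasito [Adi].

The restriction on the characteristic is necessary.

**Theorem B.** *For every odd prime $p$ there is a triangulated $6$-sphere $\Sigma$, say with $n$ vertices, such that in characteristic $p$:*

1. *$\Delta^e(\Sigma)\not\subseteq\Delta(7,n)$;*
2. *no quotient of its face ring by a linear system of parameters has the weak Lefschetz property.*

This contradicts the arbitrary-characteristic form of the Lefschetz theorem announced in [APP]. Characteristics $0$ and $2$ are unaffected.

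### Flag spheres and aspherical manifolds

An *$\mathbb F_2$-homology $(m-1)$-sphere* is an $(m-1)$-dimensional complex in which the link of every face $\sigma$, including $\emptyset$, has the mod $2$ homology of $S^{m-1-|\sigma|}$. A *closed $\mathbb F_2$-manifold* of dimension $m$ is either a closed topological $m$-manifold or a finite complex whose vertex links are such spheres.

The Singer conjecture says that the $L^2$-Betti numbers of a closed aspherical manifold vanish outside the middle dimension. For right-angled Coxeter groups it implies the conjecture of Charney and Davis [CD] on flag spheres, which is Corollary D below.

Davis and Okun [DO] proved this case of the Singer conjecture for $m\le4$, and hence the Charney–Davis conjecture for flag $3$-spheres. In higher dimensions both were known only for special families. The Charney–Davis inequality holds for order complexes of Gorenstein\* posets [Kar]. The Singer conjecture holds for barycentric subdivisions of odd-dimensional spheres [AOS3]. The recent preprint [Ref] reduces its mod $2$ version for right-angled Coxeter groups to minimal flag triangulations of even-dimensional spheres.

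A group is *normally poly-free* if it has a finite series of normal subgroups whose successive quotients are free, of any rank.

**Theorem C.** *Let $M$ be a closed aspherical $\mathbb F_2$-manifold of dimension $m$.*

1. *If $\pi_1M$ is virtually normally poly-free and $m$ is even, then $(-1)^{m/2}\chi(M)\ge0$.*
2. *If a finite-index subgroup of $\pi_1M$ embeds in a right-angled Artin group, then for every $j\ne m/2$,*
$$b_j^{(2)}(\pi_1M)=0\qquad\text{and}\qquad \inf_{M'\to M}\frac{b_j(M';\mathbb F_2)}{\deg(M'\to M)}=0,$$
*where the infimum is over finite covers.*

Part 2 covers all virtually special fundamental groups. These include finite-index subgroups of Coxeter groups [HW] and cocompactly cubulated hyperbolic groups [Ago].

**Corollary D (Charney–Davis conjecture).** *Every flag $\mathbb F_2$-homology $(2k-1)$-sphere $L$, and in particular every flag triangulation of $S^{2k-1}$, satisfies*
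$$(-1)^k\sum_{\sigma\in L}\left(-\tfrac12\right)^{|\sigma|}\ \ge\ 0 .$$

### Method

Theorems A and C are both proved by taking the tensor square of a class in characteristic $2$ and evaluating a functional that kills the cross terms. The result is zero for a topological or homological reason, yet it still detects the original class.

Sarkaria proposed relating shifting to the van Kampen obstruction (see [Nev, Chapter 5]), and Davis and Okun [DO] related that obstruction to the Singer conjecture. Differentiating a quadratic form in characteristic $2$ is the idea of Papadakis and Petrotou [PP]. It was used on the moment curve in [AHKKS]. For graphs, the isomorphism in Lemma 2.2 is due to Crespo Ruiz and Santos [CS]. Theorem B adapts the use of odd torsion in [AOS1].

Sections 5–7 are logically independent of Sections 2–4.

## 2. The two face rings on the moment curve

Let $K$ be a complex on $[n]$, with $n>d$. Let $t_1,\dots,t_n$ be distinct elements of a field $\mathbb K$. Write $\mathbb K[K]$ for the face ring, with generators $x_v$, and $E(K)$ for the exterior face ring, with generators $e_v$. A set used as a subscript denotes the product in increasing order.

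For $g\in\mathbb K[z]$, put $\theta[g]=\sum_v g(t_v)x_v$. Define
$$\theta_i=\theta[z^i],\qquad \eta_i=\sum_v t_v^ie_v,\qquad A=\mathbb K[K]/(\theta_0,\dots,\theta_{d-1}),\qquad \ell=\theta_d .$$
For $\sigma\subseteq[n]$, put
$$V(\sigma)=\prod_{u<v\text{ in }\sigma}(t_v-t_u),\qquad \pi_\sigma(z)=\prod_{u\in\sigma}(z-t_u).$$

**Lemma 2.1.** *Modulo $\theta_0,\dots,\theta_{d-1}$, a monomial of degree $j\le d$ with support $\rho$ is a linear combination of monomials $x_\sigma$ with $|\sigma|=j$ and $\sigma\supseteq\rho$.*

*Proof.* Suppose $x_u^2$ divides the monomial. Choose $g$ of degree less than $|\rho|$ with $g(t_u)=1$ and $g(t_v)=0$ for $v\in\rho\setminus\{u\}$. The relation $\theta[g]=0$ replaces one factor $x_u$ by variables outside $\rho$. This strictly enlarges the support. Repeat. ∎

**Lemma 2.2.** *Let $1\le s\le r$ and $r+s=d+1$. The map $\psi(e_\sigma)=V(\sigma)x_\sigma$ induces an isomorphism*
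$$\big(E(K)/(\eta_0,\dots,\eta_{s-1})\big)_r\ \cong\ A_r .$$
*It carries the multiples of $\eta_s\eta_{s+1}\cdots\eta_r$ onto $\ell^{2r-d}A_{d-r}$.*

*Proof.* For $|\rho|=r-1$ we have $\psi(e_\rho\eta_i)=V(\rho)\,x_\rho\,\theta[z^i\pi_\rho]$. This vanishes in $A$ for $i<s$, so the map is well defined. It is onto by Lemma 2.1.

If $K$ is the full simplex, both sides have dimension $\binom{n-s}{r}$, so the map is an isomorphism. Passing to a general $K$ divides the left side by the span of the $e_\sigma$ with $\sigma\notin K$. By Lemma 2.1, it divides the right side by the span of the corresponding $x_\sigma$. So the map is an isomorphism for every $K$.

Put $q=r-s+1=2r-d$, and let $|\rho|=s-1=d-r$. The Vandermonde and Cauchy–Binet formulas give
$$
\begin{aligned}
\psi(e_\rho\eta_s\cdots\eta_r)&=V(\rho)x_\rho\sum_{|\tau|=q}V(\tau)^2\prod_{v\in\tau}t_v^s\pi_\rho(t_v)x_v\\
&=V(\rho)x_\rho\det\big(\theta[z^{s+i+j}\pi_\rho]\big)_{0\le i,j<q}.
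\end{aligned}
$$
The polynomial $z^{s+i+j}\pi_\rho$ is monic of degree $d+i+j-(q-1)$. In $A$, the entries above the antidiagonal therefore vanish, and those on it equal $\ell$. The determinant is $\pm\ell^q$. Finally, the $x_\rho$ span $A_{d-r}$ by Lemma 2.1. ∎

## 3. Proof of Theorem A

**Theorem 3.1.** *Let $\mathbb K=\mathbb F_2(t_1,\dots,t_n)$, with the $t_v$ indeterminates. If $K$ almost embeds in $S^{d-1}$, then*
$$\ell^{2r-d}A_{d-r}=A_r\qquad\text{for } d/2<r\le d.$$

*Proof.* Put $h=\lceil d/2\rceil$.

**Step 1: the obstruction.** Let $\Diamond$ be the boundary of the cross-polytope with vertices $v^+,v^-$ for $v\in[n]$. Its faces are the sets $\sigma^+\cup\tau^-$ with $\sigma\cap\tau=\emptyset$. Let $\iota$ be the antipodal map, and let $w\in H^1(\Diamond/\iota;\mathbb F_2)$ be the class of the double cover.

An $\iota$-invariant $d$-cycle $c$ with coefficients in $\mathbb K$ determines a cycle $\bar c$ of $\Diamond/\iota$: each orbit of simplices receives the common coefficient of its two members. Put $\nu(c)=\langle w^d,\bar c\rangle\in\mathbb K$. This linear functional has three properties.

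(i) *If $a$ is a $d$-cycle, then $\nu(a+\iota a)=0$.* Indeed, $\overline{a+\iota a}$ is the image of $a$, and $w$ pulls back to zero on $\Diamond$.

(ii) *If $|S|=d+1$, then $\nu=1$ on the fundamental cycle of the cross-polytope boundary with vertices $S^+\cup S^-$.* Its quotient is $\mathbb{RP}^d$.

(iii) *We have $\nu(c)=0$ if $c$ is supported on the deleted join*
$$J=\{\sigma^+\cup\tau^-\in\Diamond:\ \sigma,\tau\in K\}.$$
To see this, let $f:|K|\to S^{d-1}\subset\mathbb R^d$ be an almost embedding. The map
$$a x^++(1-a)y^-\longmapsto af(x)-(1-a)f(y)$$
is odd and nowhere zero on $J$. So $J$ maps equivariantly to $S^{d-1}$, and $w^d$ vanishes on $J/\iota$.

Properties (ii) and (iii) also show that $\dim K\le d-1$.

**Step 2: a supply of cycles.** Let
$$\Lambda=\{\lambda\in\mathbb K^n:\ \theta_0(\lambda)=\dots=\theta_{d-1}(\lambda)=0,\ \ell(\lambda)=1\}.$$
Regard simplicial chains as elements of the exterior algebra on the vertices. The boundary is then the derivation sending each vertex to $1$. For $\lambda,\mu\in\Lambda$, define
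$$c(\lambda,\mu)=\bigwedge_{i=0}^d\ \sum_vt_v^i(\lambda_vv^++\mu_vv^-)=\sum_{|S|=d+1}V(S)\bigwedge_{v\in S}(\lambda_vv^++\mu_vv^-).$$
The $i$-th factor of the first expression has boundary $\theta_i(\lambda)+\theta_i(\mu)=0$, so $c(\lambda,\mu)$ is a cycle. The second expression shows that it lies in $\Diamond$. Clearly $\iota c(\lambda,\mu)=c(\mu,\lambda)$. By (ii),
$$\nu(c(\lambda,\lambda))=\Phi(\lambda),\qquad\text{where}\quad\Phi(\lambda)=\sum_{|S|=d+1}V(S)\lambda_S.$$

**Step 3: differentiation.** Let $\partial_\sigma=\prod_{u\in\sigma}\partial/\partial t_u$, acting on $\mathbb K$. We claim that
$$\partial_\sigma\big(\Phi(\lambda)\big)=V(\sigma)^4\lambda_\sigma^2\qquad(\lambda\in\Lambda,\ |\sigma|=h).\tag{1}$$

In characteristic $2$, $\Phi(\lambda)$ is the sum of $\prod_it_{\phi(i)}^i\lambda_{\phi(i)}$ over all injections $\phi:\{0,\dots,d\}\to[n]$. Möbius inversion over the set partitions $\mathcal P$ of $\{0,\dots,d\}$ gives
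$$\Phi(\lambda)=\sum_{\mathcal P}\prod_{B\in\mathcal P}\Big((|B|-1)!\sum_v\prod_{i\in B}t_v^i\lambda_v\Big).$$
Blocks of size at least $3$ contribute $0$. A singleton $\{i\}$ contributes $\theta_i(\lambda)$, which is $0$ for $i<d$ and $1$ for $i=d$. Hence, for either parity of $d$,
$$\Phi(\lambda)=\sum_{\mathcal M}\prod_{\{i,j\}\in\mathcal M}p_{i+j},\qquad p_k=\sum_v\lambda_v^2t_v^k,$$
where $\mathcal M$ runs over the perfect matchings of $\{0,\dots,2h-1\}$.

Derivations kill squares. So $\partial p_k/\partial t_u$ is $0$ for even $k$, and is the square $\lambda_u^2t_u^{k-1}$ for odd $k$. A term of $\partial_\sigma\Phi(\lambda)$ therefore survives only if each of the $h$ factors is differentiated exactly once and each pair has the form $\{2a,2b+1\}$. Summing over pairs of bijections $a,b:\sigma\to\{0,\dots,h-1\}$, we get
$$\partial_\sigma\big(\Phi(\lambda)\big)=\lambda_\sigma^2\sum_{a,b}\prod_{u\in\sigma}t_u^{2a(u)+2b(u)}=\lambda_\sigma^2V(\sigma)^4 .$$
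This proves (1).

**Step 4: squaring a functional.** We show that
$$\ell^{r-h}A_h\subseteq\ell^{2r-d}A_{d-r}.\tag{2}$$

Let $\omega$ be a linear functional on $A_r$ that vanishes on $\ell^{2r-d}A_{d-r}$. Pull it back to the forms of degree $r$ on the subspace $\{\theta_0=\dots=\theta_{d-1}=0\}$ of $\mathbb K^n$. Such a form is determined by its values on $\Lambda$, because $\mathbb K$ is infinite and $\ell$ is nonzero on the subspace. So $\omega$ is a finite combination of evaluations:
$$\omega=\sum_j\alpha_j\operatorname{ev}_{\lambda^{(j)}},\qquad \alpha_j\in\mathbb K,\quad\lambda^{(j)}\in\Lambda .$$

For every $\sigma\subseteq[n]$, put $\omega_\sigma=\sum_j\alpha_j\lambda^{(j)}_\sigma$. If $|\sigma|\le r$, then $\omega_\sigma=\omega(x_\sigma\ell^{r-|\sigma|})$, and this is zero when $|\sigma|\le d-r$ or $\sigma\notin K$.

Consider the invariant cycle
$$c=\sum_{j,k}\alpha_j\alpha_k\,c(\lambda^{(j)},\lambda^{(k)}).$$
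Its coefficient on a $d$-face $\sigma^+\cup\tau^-$ is $V(\sigma\cup\tau)\,\omega_\sigma\omega_\tau$. Suppose this is nonzero. Then both $|\sigma|$ and $|\tau|$ exceed $d-r$. Their sum is $d+1$, so both are at most $r$, and hence $\sigma,\tau\in K$. Thus $c$ is supported on $J$.

By (iii), $\nu(c)=0$. By (i), the terms with $j\ne k$ contribute nothing. Therefore
$$\sum_j\alpha_j^2\,\Phi(\lambda^{(j)})=0 .$$
Apply $\partial_\sigma$ with $|\sigma|=h$. By (1), we get $V(\sigma)^4\omega_\sigma^2=0$. So $\omega(x_\sigma\ell^{r-h})=0$ for all $h$-sets $\sigma$. By Lemma 2.1, $\omega$ vanishes on $\ell^{r-h}A_h$. This proves (2).

**Step 5: conclusion.** It remains to show that $A_r=\ell^{r-h}A_h$. For this it suffices that $(A/\ell A)_{h+1}=0$.

If $d$ is odd, then (2) with $r=h$ gives the stronger statement $(A/\ell A)_h=0$.

If $d$ is even, the cone over $K$ with a new apex $o$ almost embeds in $S^d$. By the odd case, its face ring over $\mathbb K(t_o)$ vanishes in degree $h+1$ modulo the forms $\theta[g]$ with $\deg g\le d+1$. The form $\theta[1]$ eliminates $x_o$. The remaining generators $\theta[(z-t_o)z^i]$, for $0\le i\le d$, do not involve $x_o$. They become $\theta_0,\dots,\theta_d$ after rescaling the variables. Hence $(A/\ell A)_{h+1}=0$. ∎

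*Proof of Theorem A.* Fix $1\le s\le r$ with $r+s=d+1$. By Theorem 3.1 and Lemma 2.2, there are linear forms in characteristic $2$ for which
$$\big(\mathbb K[K]/(y_1,\dots,y_d,\,y_{d+1}^{\,r-s+1})\big)_r=0,\qquad \big(E(K)/(f_1,\dots,f_s,\,f_{s+1}\cdots f_{r+1})\big)_r=0.\tag{3}$$
Each condition says that some minor is nonzero, in a matrix whose entries are integer polynomials in the coefficients of the forms. So (3) holds for generic forms in characteristics $2$ and $0$.

We claim that $T(r,s)$ lies in neither shifted complex. We may assume $T(r,s)\subseteq[n]$. In symmetric shifting it corresponds to the monomial $y_{d+1}^{r-s}y_{d+2}^s$, and every monomial of degree $r$ in the first ideal of (3) precedes this one. In degree $r$, the second ideal is spanned by elements $f_S$ with $S<_{\rm lex}T(r,s)$. The claim follows from the greedy definitions of shifting.

Now let $\sigma$ be a face of either shifted complex. Since $\dim K\le d-1$, we can enlarge $\sigma$ to a $d$-set $S$ by adding the smallest missing elements. Let $s$ be the least element outside $S$, and put $r=d+1-s$.

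If $S$ is not a facet of $\Delta(d,n)$, it omits an element of $[s+1,r+1]$, and in particular $s\le r$. The $r$-set $S\setminus[s-1]$ is contained in $\sigma$ and is then componentwise at least $T(r,s)$. Shiftedness makes $T(r,s)$ a face, a contradiction. ∎

For $d=2k+1$ and $r=s=k+1$, the second equation in (3) gives a surjection $E(K)_k^{\oplus(k+2)}\to E(K)_{k+1}$. This proves $f_k(K)\le(k+2)f_{k-1}(K)$.

## 4. Proof of Theorem B

Remove an open ball from the lens space $L(p,1)$ and multiply by a $2$-disc. The result is an orientable, $\mathbb F_2$-acyclic $5$-manifold with a $2$-dimensional spine. Let $N$ be a PL triangulation of its boundary, with $n_0$ vertices.

By Lefschetz duality, $N$ has the mod $2$ homology of $S^4$, and $H_1(N;\mathbb Z)=\mathbb Z/p$. Thus $\chi(N)=2$. In characteristic $p$ its Betti numbers are $b_1=b_3=1$ and $b_2=2$.

Let $Y$ be the join of $N$ with the boundary of a triangle. It is an $\mathbb F_2$-homology $6$-sphere. Let $X$ be its $3$-skeleton.

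**The complex $X$ lies in a $6$-sphere.** Write $X^\times$ for the deleted product, the union of the cells $\sigma\times\tau$ with $\sigma\cap\tau=\emptyset$. Let $\iota$ exchange the factors. The van Kampen obstruction is the pullback to $X^\times/\iota$ of the generator of $H^6(\mathbb{RP}^\infty;\mathbb Z)=\mathbb Z/2$. By the van Kampen–Shapiro–Wu theorem, a $3$-complex embeds piecewise linearly in $\mathbb R^6$ if this class vanishes (see [Mel]).

Remove one open facet $\phi$ from $Y$ to obtain an $\mathbb F_2$-acyclic complex $Z\supseteq X$. Write $Y-\sigma$ for the subcomplex induced on the vertices outside $\sigma$. For each nonempty face $\sigma$, it is $\mathbb F_2$-acyclic by Alexander duality. So $Z-\sigma$ is acyclic if $\sigma$ meets $\phi$. Otherwise it has the homology of $S^5$, generated by $\partial\phi$.

Filter $Z^\times$ by the dimension of the first factor. The first page of the mod $2$ spectral sequence has two nonzero rows. Row $0$ is the chain complex of $Z$, and row $5$ is that of $Y-\phi$. Both spaces are acyclic, so $Z^\times$ has the mod $2$ homology of $S^5$.

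By the Gysin sequence, multiplication by the class of the double cover is injective on $H^j(Z^\times/\iota;\mathbb F_2)$ for $j\ge6$. These groups therefore vanish, since the complex is finite. Hence $H^6(Z^\times/\iota;\mathbb Z)$ is finite of odd order, and the obstruction vanishes already on $Z^\times/\iota$.

So $X$ embeds piecewise linearly in $S^6$. A complex that PL embeds in a PL manifold is a subcomplex of some triangulation of that manifold [AP]. We obtain a triangulated $6$-sphere $\Sigma\supseteq X$.

**The algebra.** Work in characteristic $p$. For any linear system of parameters $\Theta$ of $N$, Schenzel's formula [Sch] gives
$$\dim(\mathbb K[N]/\Theta)_4=h_4(N)+5(b_2-b_1)=n_0 .$$
Here $h_4(N)=h_1(N)=n_0-5$ by the Dehn–Sommerville relations, since $\chi(N)=2$.

Divide $\mathbb K[Y]$ by eight generic linear forms and eliminate the three new variables. The result has the form $\mathbb K[N]/(\Theta,g_1g_2g_3)$, with the $g_i$ linear. In degree $4$ its dimension is at least $n_0-(n_0-5)=5$.

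Similarly, $E(Y)$ modulo five generic linear forms is $E(N)/(f_1,f_2,g_1g_2g_3)$, with all five forms generic. After rescaling the generators, $f_1=\eta_0$ and $f_2=\eta_1$. Lemma 2.2 with $(r,s)=(4,2)$ gives $\dim(E(N)/(f_1,f_2))_4=n_0$. In this quotient, multiplication by $g_1g_2g_3$ kills the five independent forms $f_1,f_2,g_1,g_2,g_3$. So the degree $4$ part again has dimension at least $5$.

By semicontinuity, these lower bounds hold for arbitrary linear forms. The face rings of $X$ and $Y$ agree through degree $4$, and those of $\Sigma$ surject onto those of $X$. So the bounds hold for $\Sigma$.

Thus, in any Artinian reduction of $\mathbb K[\Sigma]$, no linear form maps degree $3$ onto degree $4$. These degrees have equal dimension, so the weak Lefschetz property fails. Also, $\Delta^e(\Sigma)$ contains a $4$-set disjoint from $[5]$. It therefore contains $\{6,7,8,9\}$, which is not a face of $\Delta(7,n)$. ∎

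## 5. A vanishing lemma for cap products

From now on, unadorned tensor products are over $\mathbb F_2$ and carry the diagonal group action. A subscript $G$ denotes coinvariants, and $\iota$ exchanges two tensor factors.

**Lemma 5.1.** *Let $G$ be a group and $N$ a left $\mathbb F_2G$-module such that*
$$H_j(G;N\otimes N)=0\qquad\text{for all }j>0 .$$
*If $x\in H^i(G;N)$, $\mu\in H_m(G;\mathbb F_2)$ and $m>2i$, then $x\cap\mu=0$ in $H_{m-i}(G;N)$.*

*Proof.* Let $C$ be the mod $2$ singular chain complex of the universal cover of a $K(G,1)$. Steenrod's cup-$s$ construction [Ste] gives $G$-maps $\nabla_s:C\to C\otimes C$ of degree $s\ge0$. Here $\nabla_0$ is the Alexander–Whitney map, and, with $\nabla_{-1}=0$,
$$\partial\nabla_s+\nabla_s\partial=(1+\iota)\nabla_{s-1},\qquad \nabla_s\sigma=\sigma\otimes\sigma\ \text{ for every $s$-simplex }\sigma.\tag{4}$$

Let $P\to N$ be a free resolution. A cocycle representing $x$ lifts to a $G$-chain map $f:C\to P$ of degree $-i$. Represent $\mu$ by a cycle $\sum_k\sigma_k$ of $C_G$, also denoted $\mu$.

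It suffices to show that $f\mu$ is a boundary in $P_G$. Indeed, consider the cycle $(1\otimes f)\nabla_0\mu$ in $(C\otimes P)_G$. The augmentation of $P$ sends it to $x\cap\mu$. The augmentation of $C$ sends it to $f\mu$ and induces an isomorphism on homology.

The complex $P\otimes P$ is a free resolution of $N\otimes N$. By hypothesis, $B=(P\otimes P)_G$ is therefore exact in positive degrees. Put
$$a_s=(f\otimes f)\nabla_s\mu\ \in\ B_{m-2i+s}\qquad(s\ge0),$$
and $a_{-1}=0$. By (4), $\partial a_s=(1+\iota)a_{s-1}$.

Starting from $b_{-2}=b_{-1}=0$, we construct elements $b_s\in B_{m-2i+s+1}$ such that
$$a_s=\partial b_s+(1+\iota)b_{s-1}.\tag{5}$$
Given (5) for $s-1$, we have
$$\partial\big(a_s+(1+\iota)b_{s-1}\big)=(1+\iota)(a_{s-1}+\partial b_{s-1})=(1+\iota)^2b_{s-2}=0 .$$
This cycle has degree $m-2i+s>0$, so it is a boundary. This defines $b_s$.

Now let $u$ be any $\mathbb F_2$-valued cocycle of degree $m-i$ on $P_G$. The functional $u\otimes u$ on $B$ vanishes on boundaries and on the image of $1+\iota$. By (5) and (4),
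$$0=(u\otimes u)(a_m)=\sum_ku(f\sigma_k)^2=\sum_ku(f\sigma_k)=u(f\mu).$$
Every cocycle vanishes on $f\mu$, so $f\mu$ is a boundary. ∎

## 6. A division ring with no higher Tor

A ring homomorphism $R\to R'$ is a *homological epimorphism* if multiplication $R'\otimes_RR'\to R'$ is bijective and $\operatorname{Tor}^R_j(R',R')=0$ for $j>0$.

Resolving by free $R'$-modules then gives $R'\otimes_R^{\mathbf L}B\simeq B$ for every left $R'$-module $B$. So Tor groups of $R'$-modules are the same over $R$ and over $R'$. In particular, homological epimorphisms are closed under composition.

A *fir* is a ring whose left and right ideals are all free, of unique rank. A $k\times k$ matrix is *full* if it is not the product of a $k\times(k-1)$ matrix and a $(k-1)\times k$ matrix. We use two theorems of Cohn [Coh, Chapters 4 and 5].

* The coproduct of a family of firs over a division ring is a fir.
* If $S$ is a fir, the ring $U(S)$ obtained by universally inverting all full matrices is a division ring containing $S$.

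The next lemma is standard; see [Sco, Chapter 4]. We include the proof.

**Lemma 6.1.** *If an $\mathbb F_2$-algebra $S$ is a fir, then $S\to U=U(S)$ is a homological epimorphism.*

*Proof.* The universal property makes $S\to U$ a ring epimorphism. So $U\otimes_SU=U$, and $S$-linear maps between $U$-modules are $U$-linear.

The $U$-modules are exactly the $S$-modules on which every full matrix acts invertibly. By the five lemma, this class is closed under extensions. Hence $\operatorname{Ext}^1_S(U,B)=0$ for every $U$-module $B$. Taking $B=\operatorname{Hom}_{\mathbb F_2}(U,\mathbb F_2)$ gives $\operatorname{Tor}_1^S(U,U)=0$. The higher Tor groups vanish because a fir is hereditary. ∎

**Proposition 6.2.** *Let $G$ be normally poly-free. There is a homological epimorphism $\mathbb F_2G\to D$ to a division ring, together with an involutory anti-automorphism $*$ of $D$ satisfying $g^*=g^{-1}$ for $g\in G$.*

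*Proof.* Let $1=G_0\le\dots\le G_l=G$ be a normal series with free quotients. We construct homological epimorphisms
$$\mathbb F_2G=R_0\to R_1\to\dots\to R_l$$
with the following properties.

* The ring $R_i$ is graded by $G/G_i$, and each $g\in G$ has degree $gG_i$.
* Its identity component $D_i$ is a division ring.
* It has an involutory anti-automorphism $*$ with $D_i^*=D_i$ and $g^*=g^{-1}$.

The ring $R_0$ has these properties, and $D=R_l$ will be the required ring.

Given $R_i$, let $S$ be the sum of its components with degrees in $G_{i+1}/G_i$. This subring is generated by $D_i$ and $G_{i+1}$, so it is $*$-invariant. Lift a free basis of $G_{i+1}/G_i$ to $G_{i+1}$. Then $S$ is the coproduct over $D_i$ of the skew Laurent polynomial rings generated by the lifts. These are principal ideal domains, so $S$ is a fir. Put $U=U(S)$.

Let $Q=G/G_{i+1}$, and choose representatives $g_q\in G$ with $g_1=1$. Then $R_i=\bigoplus_{q\in Q}Sg_q$ is a crossed product. Its multiplication is given by automorphisms $\alpha_q(a)=g_qag_q^{-1}$ of $S$ and units $\kappa_{q,q'}=g_qg_{q'}g_{qq'}^{-1}$ of $S$.

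Automorphisms preserve full matrices, so each $\alpha_q$ extends uniquely to $U$. By uniqueness, the identities $\alpha_q\alpha_{q'}=\operatorname{Inn}(\kappa_{q,q'})\alpha_{qq'}$ persist. The same data therefore define a crossed product
$$R_{i+1}=\bigoplus_{q\in Q}Ug_q\ \supseteq\ R_i,\qquad D_{i+1}=U.$$

Applying $*$ and transposing also preserves full matrices, so $*$ extends uniquely to $U$. By uniqueness, it remains an involution and commutes with each $\alpha_q$. It therefore extends to $R_{i+1}$ by $(ug_q)^*=g_q^{-1}u^*$.

Finally, $R_{i+1}=U\otimes_SR_i$ as a right $R_i$-module, and $R_i$ is free as a left $S$-module. Hence
$$\operatorname{Tor}^{R_i}_j(R_{i+1},R_{i+1})=\operatorname{Tor}^S_j(U,R_{i+1})=\bigoplus_{q\in Q}\operatorname{Tor}^S_j(U,U).$$
By Lemma 6.1, this vanishes for $j>0$, and multiplication identifies it with $R_{i+1}$ for $j=0$. ∎

## 7. Proofs of Theorem C and Corollary D

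First recall that every subgroup of a finitely generated right-angled Artin group $A_\Gamma$ is normally poly-free (compare [HS]). For a vertex $v$, the group $A_\Gamma$ is an HNN extension of $A_{\Gamma-v}$ with stable letter $v$. The kernel of the retraction killing $v$ meets every conjugate of $A_{\Gamma-v}$ trivially. It therefore acts freely on the Bass–Serre tree, so it is free. Killing the vertices one at a time gives a normal series with free quotients, which we intersect with the subgroup.

*Proof of Theorem C.* All the assertions may be checked on a finite cover. So we may assume that $G=\pi_1M$ is normally poly-free and, in part 2, that it lies in a right-angled Artin group. Let $D$ be given by Proposition 6.2.

The space $M$ has the homotopy type of a finite complex. So $\mathbb F_2$ has a finite resolution $C$ by finitely generated free $\mathbb F_2G$-modules. Put
$$b_j(G;D)=\dim_DH_j(D\otimes_{\mathbb F_2G}C).$$

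Let $N=D$, with $G$ acting by left multiplication. Turn $N$ into a right module by $a\cdot g=g^{-1}a$. The involution identifies this right module with $D$ under right multiplication. Consequently,
$$H_j(G;N)\cong H_j(D\otimes_{\mathbb F_2G}C),\qquad H_j(G;N\otimes N)\cong\operatorname{Tor}_j^{\mathbb F_2G}(D,D).$$
The last group vanishes for $j>0$, so Lemma 5.1 applies. It shows that
$$\cap\,[M]:\ H^i(G;N)\longrightarrow H_{m-i}(G;N)$$
is zero for $2i<m$. By mod $2$ Poincaré duality with local coefficients, this map is an isomorphism. So both groups vanish.

The group $H^i(G;N)$ is the $D$-dual of $H_i(D\otimes_{\mathbb F_2G}C)$. We conclude that
$$b_j(G;D)=0\qquad\text{for all }j\ne m/2.\tag{6}$$
Since $\chi(M)=\sum_j(-1)^jb_j(G;D)$, part 1 follows.

In part 2, $G$ is residually torsion-free nilpotent, as is every subgroup of a right-angled Artin group. For such a group with a finite $K(G,1)$, and any field $\mathbb F$, there is a division ring $\mathcal D_{\mathbb FG}\supseteq\mathbb FG$ with the following properties. All three are recalled in [AOS3, Section 2].

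* For every homomorphism from $\mathbb FG$ to a division ring $D'$, we have $b_j(G;\mathcal D_{\mathbb FG})\le b_j(G;D')$ [Jai].
* We have $b_j(G;\mathcal D_{\mathbb FG})=\inf_Hb_j(H;\mathbb F)/[G:H]$, where $H$ runs over the finite-index subgroups [AOS2, Theorem 3.6].
* We have $b_j(G;\mathcal D_{\mathbb QG})=b_j^{(2)}(G)$.

Since $b_j(H;\mathbb Q)\le b_j(H;\mathbb F_2)$, these give
$$b_j^{(2)}(G)\ \le\ \inf_H\frac{b_j(H;\mathbb F_2)}{[G:H]}\ \le\ b_j(G;D).$$
Part 2 now follows from (6). ∎

*Proof of Corollary D.* Let $L$ have vertex set $[n]$. Let $P_L\subseteq[-1,1]^n$ be the union of the faces of the cube whose set of free coordinates belongs to $L$. Every vertex link of $P_L$ is $L$, so $P_L$ is a closed $\mathbb F_2$-manifold of dimension $2k$.

Because $L$ is flag, $P_L$ is locally CAT(0), and hence aspherical. Its fundamental group is the commutator subgroup of the right-angled Coxeter group of $L$. This subgroup embeds in the right-angled Artin group of $L$. For these standard facts, see [Dav] and [AOS3, Section 3].

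Theorem C(1) gives $(-1)^k\chi(P_L)\ge0$. Counting cubes,
$$\chi(P_L)=2^n\sum_{\sigma\in L}\left(-\tfrac12\right)^{|\sigma|}.\qquad∎$$
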